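# Marked length spectrum rigidity for polynomial automorphisms of $\mathbb C^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f,g$ be polynomial automorphisms of $\mathbb C^2$ of positive entropy. We prove that a topological conjugacy between their Julia sets which preserves the unstable Lyapunov exponents of saddle cycles is the restriction of a polynomial automorphism, up to complex conjugation. No hyperbolicity, dissipativity or genericity is assumed. This solves the $C^1$ rigidity problem of Friedland and Milnor. We also deduce that the unmarked multiplier spectrum determines every such automorphism up to finitely many conjugacy classes.

## 1. Introduction

A polynomial automorphism $f$ of $\mathbb C^2$ is *loxodromic* if it has positive entropy. Let $J^*_f$ be the closure of its saddle periodic points. For a point $q$ of period $n$, let $\chi_f(q)$ be $\frac1n$ times the logarithm of the spectral radius of $Df^n_q$. Write $\sigma$ for complex conjugation on $\mathbb C^2$, and $\bar g=\sigma g\sigma$.

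### Previous results

Friedland and Milnor [FM] proved that if two quadratic Hénon maps $f,g$ are $C^1$ conjugate, then $f$ is polynomially conjugate to $g$ or $\bar g$. In arbitrary degree, the best known results are due to Cantat and Dujardin.

* A biholomorphic conjugacy between loxodromic automorphisms is polynomial [CD1].
* If $f,g$ are real-analytically conjugate, and $f$ has a saddle with two non-real eigenvalues, then $f$ is polynomially conjugate to $g$ or $\bar g$ [CD2].
* A single Hénon map of given degree is determined up to finitely many choices by its trace spectrum, by its unstable multiplier spectrum, or by its $C^1$ conjugacy class. A generic one is determined by its multiplier spectrum. For compositions of Hénon maps, finiteness holds if the degree and Jacobian of *each factor* are prescribed [CD3]. The general case is left open there.

In one variable, finiteness is due to McMullen [Mc] and marked length spectrum rigidity to Ji and Xie [JX].

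### New results

**Theorem A.** *Let $f,g$ be loxodromic, and let $h:J^*_f\to J^*_g$ be a homeomorphism with $hf=gh$. Assume that $\chi_g(h(q))=\chi_f(q)$ whenever $q$ or $h(q)$ is a saddle. Then there is a polynomial automorphism $U$ such that either*

* *$h=U|_{J_f^*}$ and $UfU^{-1}=g$, or*
* *$h=\sigma U|_{J_f^*}$ and $UfU^{-1}=\bar g$.*

*If $h$ preserves the unstable multipliers themselves, the first alternative holds.*

**Corollary B.** *Suppose that loxodromic automorphisms $f,g$ are conjugate by a $C^1$ diffeomorphism of $\mathbb C^2$, or merely by one defined near $J^*_f$ and mapping $J_f^*$ onto $J^*_g$. Then $f$ is polynomially conjugate to $g$ or $\bar g$, and the conjugacy agrees on $J^*_f$ with $U$ or $\sigma U$, for a polynomial automorphism $U$.*

Agreement on all of $\mathbb C^2$ can fail, even for $C^\infty$ conjugacies [CD1, §3].

The *trace spectrum* of $f$ is the sequence of multisets $\{\operatorname{tr}Df^n_z: f^n(z)=z\}$, counted with multiplicity. It is determined by the multiplier spectrum.

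**Theorem C.**

1. *A connected holomorphic family of Friedland–Milnor normal forms in which the traces of all saddles are locally constant is constant. In particular, an irreducible algebraic family in which every saddle persists as a saddle is trivial.*
2. *Only finitely many conjugacy classes of loxodromic automorphisms share a given trace spectrum.*

Uniqueness fails in (2). If $f$ has Jacobian $1$, then $f$ and $f^{-1}$ have the same spectrum. They are not conjugate if $f$ is a composition of three Hénon maps of degrees $2,3,4$.

**Corollary D.** *Let $f$ be loxodromic.*

1. *The function $\chi_f$ is not constant on the saddles.*
2. *If all unstable multipliers of saddles are real, then $f$ is conjugate to a real automorphism with $J^*\subset\mathbb R^2$.*

### Method and credit

The exponents determine the modulus of a number $\omega$ attached to each homoclinic point. Expanding $\omega$ along concatenations of homoclinic orbits, we recover the positions of these points on the stable and unstable manifolds (§§4–6). An algebraization theorem (§3) turns these positions into a polynomial map. The same theorem rules out the cases in which the expansions degenerate.

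The use of cycles shadowing homoclinic orbits follows [EvS, JX, CD2] and, together with normal forms, [DKL]. The first step of §3 is a Cantor set version of the lemmas of Journé and de la Llave [Jo, dlL], in the spirit of the Bernstein–Siciak cross theorem. Its last step is Siegel's dimension count. The invariant $\kappa$ below is an analogue of the Anosov cocycle [HK]. The passage to families uses ideas of [Mc, DL].

## 2. Homoclinic data

### Known facts

We use the inclination lemma, shadowing and structural stability for compact hyperbolic sets [KH], and the following results. In (F3) and (F4), $f$ is a composition of Hénon maps, of total degree $d$.

**(F1)** [FM] Every loxodromic automorphism is conjugate to a *normal form*: a composition of maps $(x,y)\mapsto(a_iy+p_i(x),x)$, with $p_i$ monic and centered of degree at least $2$. A conjugacy class has finitely many normal forms. The map $f^n$ has $d^n$ fixed points, counted with multiplicity.

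**(F2)** A loxodromic automorphism preserves no algebraic curve [BS1] and no algebraic foliation [Br].

**(F3)** [BS1, BLS1, BLS2] The Green functions $G^\pm\ge0$ are continuous and plurisubharmonic. The set of bounded orbits is the compact set $K=\{G^++G^-=0\}$, and $J^*$ is the support of its equilibrium measure. Hence, for each open set $B$ meeting $J^*$, some polynomial $P$ satisfies $\max_K|P|>\max_{K\setminus B}|P|$. All but $o(d^n)$ fixed points of $f^n$ are saddles. The homoclinic points of a saddle lie in $J^*$, and the transverse ones are dense in $J^*$.

**(F4)** [BS3] Put $T^\pm=dd^cG^\pm$. Let $S$ be the current of integration on a local unstable manifold of a saddle fixed point, multiplied by a nonnegative cutoff function which is positive at the saddle. Then $d^{-n}f^n_*S$ converges to a positive multiple of $T^-$. The same holds for stable manifolds, $f^{-1}$ and $T^+$.

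By (F2), every infinite invariant set is Zariski dense. From now on all maps are in normal form.

### The invariant $\omega$

Let $p$ be a saddle fixed point of $f$, with eigenvalues $|\mu|<1<|\lambda|$. Parametrize its invariant manifolds $W^u,W^s$ by injective entire immersions $\psi_u,\psi_s$ with
$$f\psi_u(\zeta)=\psi_u(\lambda\zeta),\qquad f\psi_s(\eta)=\psi_s(\mu\eta),\qquad \det(\psi_u'(0),\psi_s'(0))=1 .$$
Holomorphic objects "along $W^u$" or "along $W^s$" are holomorphic in these parameters. For a homoclinic point $a=\psi_u(\zeta(a))=\psi_s(\eta(a))\neq p$, put
$$\omega(a)=\det\big(\psi_u'(\zeta(a)),\psi_s'(\eta(a))\big).$$
Then $\omega(fa)=\omega(a)$, and $\mathcal H=\{\omega\ne0\}$ is the set of transverse homoclinic points. Both $\zeta(\mathcal H)$ and $\eta(\mathcal H)$ accumulate at $0$. So an entire function of $\zeta$, or of $\eta$, is determined by its values on $\mathcal H$.

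Every statement below has a mirror image, obtained by replacing $f$ by $f^{-1}$ and $\det$ by $-\det$.

For $a,c\in\mathcal H$, the union of $p$ and the orbits of $a$ and $c$ is a hyperbolic set. For large $n$, consider the pseudo-orbit equal to $f^{j+n}(a)$ for $j<-n/2$ and to $f^j(c)$ for $j\ge -n/2$. It is shadowed by a unique orbit. We denote the point at time $0$ of that orbit by
$$a*_nc\in\mathcal H .$$
Shadowing also gives saddles $q_n$ satisfying the hypothesis of the next lemma, when $a\in\mathcal H$.

**Lemma 2.1.** *Let $a$ be a homoclinic point, not necessarily transverse. Suppose that $f^n(q_n)=q_n$ and $\max_{|j|\le n/2}\operatorname{dist}(f^jq_n,f^ja)\to0$. Then the eigenvalues of $\lambda^{-n}Df^n_{q_n}$ tend to $\omega(a)$ and $0$.*

*Proof.* The determinant $(\mu/\lambda)^n$ tends to $0$, so it suffices to compute the trace.

The powers of $\lambda^{-1}Df_p$ converge to the projection $\Pi w=\det(w,\psi_s'(0))\psi_u'(0)$. An orbit segment $z_0,\dots,z_m$ in a small $\varepsilon$-neighborhood of $p$ has $\sum_j\operatorname{dist}(z_j,p)=O(\varepsilon)$. Therefore $\lambda^{-m}Df^m_{z_0}=(\lambda^{-1}Df_p)^m+O(\varepsilon)$.

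It follows that the matrices $M_k=\lambda^{-2k}Df^{2k}_{f^{-k}a}$ are bounded, and that
$$\lim_{k\to\infty}\limsup_{n\to\infty}\big|\lambda^{-n}\operatorname{tr}Df^n_{q_n}-\operatorname{tr}(\Pi M_k)\big|=0 .$$
Finally, $\operatorname{tr}(\Pi M_k)=\det(M_k\psi_u'(0),\psi_s'(0))$. This differs by $o(1)$ from
$$\det\big(M_k\psi_u'(\lambda^{-k}\zeta(a)),\psi_s'(\mu^k\eta(a))\big)=\omega(f^ka)=\omega(a).\qquad∎$$

Let $g$ be a second loxodromic automorphism, with a saddle fixed point $\tilde p$. Its data carry tildes. A *marking* is a bijection $h:\mathcal H\cup\{p\}\to\tilde{\mathcal H}\cup\{\tilde p\}$ such that $hf=gh$, and such that $h$ and $h^{-1}$ are uniformly continuous on the part of their domain lying in any given compact hyperbolic set. Uniqueness of shadowing gives
$$h(a*_nc)=h(a)*_nh(c)\quad\text{for large }n. \tag{2.1}$$

All our results will follow from the next theorem.

**Theorem 2.2.** *Let $h$ be a marking with $|\tilde\lambda|=|\lambda|$ and $|\tilde\omega\circ h|=|\omega|$. Then $\tilde\omega\circ h$ is identically $\omega$ or identically $\bar\omega$. In the first case $h$, and in the second case $\sigma h$, is the restriction of a polynomial automorphism.*

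## 3. An algebraization theorem

### Two Cantor families of graphs

Choose local coordinates $(x,y)$ at $p$ in which the local unstable and stable manifolds are the $x$-axis and the $y$-axis. Put $B_r=\{|x|,|y|<r\}$. A *horizontal graph* is a curve $y=H(x)$ over the unit disk $\mathbb D$ with $|H|,|H'|\le\frac12$. *Vertical graphs* $x=V(y)$ are defined symmetrically. A horizontal and a vertical graph meet exactly once, transversally.

Rescale the coordinates so that $f^{\pm1}$ are $C^1$ close to their linear parts. Then $|x\circ f|\ge|x|$ on $B_1$, and the graph transform $\Gamma H=f(H)\cap B_1$ satisfies
$$\sup|\Gamma H|\le|\mu|^{0.95}\sup|H|,\qquad \inf|\Gamma H-\Gamma \hat H|\ge|\mu|^{1.05}\inf|H-\hat H| .$$

Fix $a_0\in\mathcal H$ on the $x$-axis in $B_{1/2}$. By the inclination lemma, some iterate of $f$ maps a small piece of the axis around $a_0$ onto a horizontal graph at positive distance from the axis. The same iterate defines a Lipschitz transform $\Gamma_*$ on graphs close to the axis. For large $m$, the maps $S_0=\Gamma^m$ and $S_1=\Gamma_*\Gamma^m$ are contractions of the space of horizontal graphs. Since the inverse iterates are Lipschitz, there is $b\in(0,1)$ with
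$$\inf|S_0H-S_1\hat H|\ge b,\qquad \inf|S_eH-S_e\hat H|\ge b\inf|H-\hat H|\quad(e=0,1).$$

For a $2$-adic integer $i=\sum i_j2^j$, put $H_i=\lim_j S_{i_0}\cdots S_{i_j}(0)$. Let $\nu$ be the $2$-adic valuation. These graphs have the following properties.

* They depend continuously on $i$, and $|H_i-H_l|\ge b^{1+\nu(i-l)}$.
* If $i\in\mathbb N$, then $H_i\subset W^u$. Otherwise $H_i\cap W^u=\emptyset$, because backward orbits from $H_i$ return infinitely often near $a_0$.
* The orbits of the points $z_i=(0,H_i(0))\in\mathcal H$, for integers $i\ge1$, lie in any prescribed neighborhood of the orbit closure of $a_0$, provided $m$ is large enough.

For small $\varepsilon$, put $H_i^\varepsilon=\Gamma^nH_i$, where $n$ is minimal with $|\mu|^{0.95n}\le\varepsilon$. Then $|H^\varepsilon_i|\le\varepsilon$ and $|H^\varepsilon_i-H^\varepsilon_l|\ge\varepsilon^{5/4}b^{\nu(i-l)}$. With $\delta=b\varepsilon^{5/4}$, we obtain
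$$\prod_{1\le l\le k+1,\ l\ne i}|H^\varepsilon_i-H^\varepsilon_l|\ge\delta^k\quad(1\le i\le k+1),\qquad \int_{\mathbb Z_2}\log|y-H^\varepsilon_i(x)|\,di\ge\log\frac\delta2 . \tag{3.1}$$
The first bound uses $\nu(j!)\le j$. For the second, compare with the graph nearest to $(x,y)$ and use $\int\nu\,di=1$ for Haar measure.

Define vertical graphs $V_j,V_j^\varepsilon$ symmetrically, with the same $b$. In the next theorem, $a_0$ and $m$ are any admissible choices.

**Theorem 3.1.** *Let $\varphi_u,\varphi_s$ be meromorphic functions along $W^u,W^s$. Assume:*

* *(a) $\varphi_u=\varphi_s$ on $\mathcal H$.*
* *(b) $\varphi_u$ is a quotient of entire functions bounded by $\exp O(d^n)$ on $|\zeta|\le|\lambda|^n$. The same holds for $\varphi_s$ on $|\eta|\le|\mu|^{-n}$.*
* *(c) There is $r\in(0,1)$ such that, for each small $\varepsilon$, the suprema of $|\varphi_u|$ on $H^\varepsilon_i\cap B_r$ and of $|\varphi_s|$ on $V_i^\varepsilon\cap B_r$ are bounded by a polynomial in the integer $i\ge1$.*

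*Then there are a neighborhood $B$ of $p$ and a holomorphic function $U$ on $B$, algebraic over the rational functions on $\mathbb C^2$, with $U=\varphi_u$ on $W^u\cap B$ and $U=\varphi_s$ on $W^s\cap B$.*

*Proof.* **Step 1: local extension.** Take $\varepsilon<r/8$ and omit it from the notation. For $k\ge0$, put
$$P=\prod_{i=1}^{k+1}(y-H_i(x)),\qquad Q=\prod_{j=1}^{k+1}(x-V_j(y)),\qquad b_k(x)=\sum_{i=1}^{k+1}\frac{\varphi_u}{\partial_yP}(x,H_i(x)).$$
Thus $b_k$ is the divided difference of $\varphi_u$ on the first $k+1$ horizontal graphs.

By (a) and (c), $\varphi_u$ and $\varphi_s$ define a holomorphic function on the nodal curve $\{PQ=0\}\subset B_r$. By Cartan's Theorem B, it has a holomorphic extension $F$ to $B_r$. We need no bound on $F$. For $|\xi|<2\varepsilon$, integration over the torus $|x|=|y|=r/2$ gives
$$(2\pi \mathrm i)^2b_k(\xi)=\iint\frac{F\,dx\,dy}{(x-\xi)P}
=\iint\frac{F\,Q(\xi,y)}{(x-\xi)PQ}\,dx\,dy+\iint\frac{Q(x,y)-Q(\xi,y)}{x-\xi}\,\frac{F}{PQ}\,dx\,dy .$$

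Compute the first term by residues in $y$. The only poles are on the $H_i$. There $F=\varphi_u$, $|\partial_yP|\ge\delta^k$, and $|Q(\xi,y)/Q(x,y)|\le(12\varepsilon/r)^{k+1}$.

Compute the second term by residues in $x$. The only poles are on the $V_j$. There $F=\varphi_s$, $|\partial_xQ|\ge\delta^k$, and $|P|\ge(r/4)^{k+1}$. The difference quotient equals $\prod_{l\ne j}(\xi-V_l(y))$, which has modulus at most $(3\varepsilon)^k$.

So, up to a factor polynomial in $k$, we have $|b_k(\xi)|\le(12\varepsilon/(r\delta))^k$. Up to the same factor, the terms of the Newton series
$$U(x,y)=\sum_{k\ge0}b_k(x)\prod_{i=1}^k(y-H_i(x))$$
are bounded on $B_{2\varepsilon}$ by $(36\varepsilon^2/(r\delta))^k$. Since $\varepsilon^2/\delta\to0$, the series converges for some $\varepsilon=\varepsilon_0$.

Put $r_0=2\varepsilon_0$. On $B_{r_0}$, the sum $U$ agrees with $\varphi_u$ on every $H_i^{\varepsilon_0}$, $i\ge1$. For $\varepsilon\le\varepsilon_0$ and an integer $j\ge1$, the graph $V_j^\varepsilon$ meets these graphs in an infinite relatively compact subset of $B_{r_0}$. So $U=\varphi_s$ on $V_j^\varepsilon\cap B_{r_0}$. In turn, $U=\varphi_u$ on $H_i^\varepsilon\cap B_{r_0}$ for all integers $i\geq1$.

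**Step 2: agreement on all sheets near $p$.** Take $\varepsilon\ll r_0$, and consider the bounded function
$$\varrho=\int\log|y-H_i^\varepsilon(x)|\,di+\int\log|x-V^\varepsilon_j(y)|\,dj$$
on $B_{r_0}$. It is at most $2\log(2\varepsilon)$ on $B:=B_\varepsilon$. By (3.1), it is at least $\log(r_0\delta/4)$ near $\partial B_{r_0}$. Choose $\varepsilon$ so that the second number is the larger.

Let $\Omega$ be a component of $\psi_u^{-1}(B_{r_0})$ meeting $\psi_u^{-1}(B)$. The curve $\psi_u(\Omega)$ meets only countably many $H_i^\varepsilon$. If it met at most one $V_j^\varepsilon$, then $\varrho\circ\psi_u$ would be bounded and harmonic on $\Omega$. This would contradict the minimum principle. That principle applies even if $\Omega$ is unbounded, since $\Omega$ is not dense in $\mathbb C$.

Hence $\psi_u(\Omega)$ has an isolated intersection with some $V_j^\varepsilon$. For positive integers $l\ne j$ tending to $j$ in $\mathbb Z_2$, the graphs $V^\varepsilon_l$ meet $\psi_u(\Omega)$ nearby. These intersections are transverse by [BLS1, Lemma 6.4]: if two disks have an isolated intersection, a disk close to and disjoint from the first meets the second transversally near that point.

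By (a) and Step 1, $\varphi_u=U\circ\psi_u$ on a set accumulating in $\Omega$, hence on $\Omega$. The argument for $\varphi_s$ is symmetric.

**Step 3: a zero estimate.** Let $R(z,w)$ be a polynomial on $\mathbb C^2\times\mathbb C$ of degree at most $D$, such that $F(z)=R(z,U(z))$ is not identically zero. For $0<\tau<1$, let $\theta_\tau=dd^c\log(|F|^2+\tau)$, a smooth semipositive form on $B$. Below, $M$ denotes constants independent of $R,D,\tau$.

Write $\varphi_u=\varphi_1/\varphi_0$ as in (b). The coordinates of $\psi_u$ also satisfy (b). So the subharmonic function
$$\log\big(|\varphi_0^DR(\psi_u,\varphi_u)|^2+\tau|\varphi_0|^{2D}\big)$$
is at most $MDd^n+O(1)$ on $|\zeta|\le|\lambda|^n$. By Jensen's formula, its Riesz mass on that disk obeys a bound of the same form. By Step 2, its Riesz measure dominates $\psi_u^*\theta_\tau$ on $\psi_u^{-1}(B)$. Divide by $d^n$ and use (F4). Together with the mirror argument, this gives
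$$\int_B\theta_\tau\wedge(T^++T^-)\le MD. \tag{3.2}$$

Fix a ball $B'\Subset B$ about $p$. By (F3), there are a polynomial $P_0$ and a point $z_*\in K\cap B'$ with $P_0(z_*)=1$ and $|P_0|<1$ on $K\setminus B'$. For a large constant $M_0$, the function $\varrho_1=M_0(G^++G^-)-\operatorname{Re}P_0$ exceeds $\varrho_1(z_*)=-1$ on $\partial B'$. For a fixed small $t>0$, the plurisubharmonic function
$$\varrho_2=\max\big(\varrho_1,\,-1+t+t\|z-z_*\|^2\big)$$
therefore equals $\varrho_1$ near $\partial B'$, and equals its second argument on a ball $B''$ about $z_*$. By Stokes' theorem and (3.2),
$$t\int_{B''}\theta_\tau\wedge dd^c\|z\|^2\le\int_{B'}\theta_\tau\wedge dd^c\varrho_2=\int_{B'}\theta_\tau\wedge dd^c\varrho_1\le MD .$$
Letting $\tau\to0$ bounds the area of the divisor of $F$ in $B''$. Lelong's inequality then gives $\operatorname{ord}_{z_*}F\le MD$.

If $U$ were transcendental, the functions $R(z,U(z))$ would form a space of dimension at least $D^3/6$. Vanishing to order $k$ at $z_*$ imposes $k(k+1)/2$ linear conditions. So some nonzero $F$ would vanish to order at least a constant times $D^{3/2}$. This is a contradiction for large $D$. ∎

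**Lemma 3.2.** *Let $Y=\mathbb C^k$ or $\mathbb P^1$. Let $U:(\mathbb C^2,p)\to Y$ be an algebraic germ whose graph is invariant under an algebraic automorphism of $\mathbb C^2\times Y$ covering $f$. Then $U$ is rational. If $Y=\mathbb C^k$, it is polynomial.*

*Proof.* The Zariski closure of the graph is an irreducible invariant surface. The largest Zariski open subset of $\mathbb C^2$ over which it is finite and étale is nonempty and $f$-invariant. By (F2), this set has finite complement, so it is simply connected. The covering is connected, hence has degree one. Thus $U$ is regular outside a finite set. ∎

## 4. Asymptotic expansions

### Formal charts

Put $L(x,y)=(\lambda x,\mu y)$. Since $f$ has constant Jacobian, the Poincaré–Dulac procedure can be carried out with divergence-free vector fields. It gives an area-preserving formal map $\Phi$ with $D\Phi(0)=(\psi_u'(0),\psi_s'(0))$ and
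$$f\circ\Phi=\Phi\circ L\circ N,$$
where $N$ is tangent to the identity and commutes with $L$. The components of $N$ are $x$ and $y$ multiplied by series in the monomials $x^iy^j$ with $\lambda^i\mu^j=1$. In these monomials $i$ and $j$ determine each other, and $N$ is the identity on the axes. The coefficients of $N^m$ are polynomials in $m$.

Write $\Phi=\sum_j\phi_j(x)y^j$. Then $\phi_0=\psi_u$, and inductively
$$\mu^j\phi_j(\lambda x)=Df_{\psi_u(x)}\phi_j(x)+(\text{an entire function}).$$
A formal solution of this equation converges, because its tail beyond a large order is the fixed point of a contraction. The equation then shows that it is entire.

So $\Phi$ defines a formal chart $\Phi_u$ along the whole of $W^u$, and similarly a formal chart $\Phi_s$ along $W^s$. We fix these charts. Except in references to the graphs of §3, $(x,y)$ now denote their coordinates.

For $a\in\mathcal H$, the parametrized curve $t\mapsto\psi_u(\zeta(a)+t)$ reads in the chart $\Phi_s$ as
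$$y=A(x)=\eta(a)+A_1x+\cdots,\qquad dt=\omega(a)^{-1}e^{\alpha(x)}dx,\qquad\alpha(x)=\alpha_1x+\alpha_2x^2+\cdots .$$
For $c\in\mathcal H$, the curve $t\mapsto\psi_s(\eta(c)+t)$ reads in the chart $\Phi_u$ as
$$x=C(y)=\zeta(c)+C_1y+\cdots,\qquad dt=\omega(c)^{-1}e^{\gamma(y)}dy,\qquad\gamma(y)=\gamma_1y+\cdots .$$
All these coefficients are functions on $\mathcal H$. The quantities $\eta,A_j,\alpha_j$ make sense for any parametrized curve crossing $W^s$ transversally. Note that $\alpha_1=-x_{tt}/x_t^2$.

### Expansions

Put $\rho=\max(|\lambda|^{-1},|\mu|)$. We say that a sequence $x_n$ has the *expansion* $\Xi\in\mathbb C[n][[u,v]]$ if, for every $k$,
$$x_n=\Xi_{\le k}(n,\lambda^{-n},\mu^n)+O(\rho^{kn}).$$
Here $\Xi_{\le k}$ is the truncation at degree $k$ in $(u,v)$. We then write $x_n\approx\Xi|_{n=0}$.

The *size* of $u^iv^j$ is $|\lambda|^{-i}|\mu|^j$. Let $[x_n]_s$ be the sum of the coefficients of the monomials of size $s$ in $\Xi|_{n=0}$. This number depends only on the sequence. Indeed, $x_n$ has a unique representation as a finite sum $\sum_{|\theta|\ge s}P_\theta(n)\theta^n+o(s^n)$ with polynomials $P_\theta$, and
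$$[x_n]_s=\sum_{|\theta|=s}P_\theta(0).$$
This description also defines $[\,\cdot\,]_s$ on conjugates of such sequences, and it commutes with conjugation.

**Convention.** In formal identities we identify monomials of equal size. The resulting ring of series is an integral domain. If $x_n=0$ for large $n$ and $x_n\approx\Xi_0$, then $\Xi_0=0$ in this ring. This takes care of all resonances.

**Lemma 4.1.** *Let $e(t)$ be a holomorphic curve crossing $W^s$ transversally at $t=0$, and put $(e_1,e_2)=\Phi_s^{-1}\circ e$. Then, locally uniformly in $\tau\in\mathbb C$ and in any holomorphic parameters,*
$$f^n(e(\lambda^{-n}\tau))\approx\Phi_u\big(u^{-1}e_1(u\tau),\,v\,e_2(u\tau)\big).$$
*The left side converges to $\psi_u(e_1'(0)\tau)$.*

*Proof.* For $k\ge2$, delete from $\Phi$ and $N^m$ all monomials divisible by $(xy)^k$. This gives an entire map $\Phi_k$ and maps $N_{k,m}$ which are polynomial in $(m,x,y)$ and commute with $L$. Modulo $(xy)^k$,
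$$f\Phi_k\equiv\Phi_kN_{k,1}L,\qquad N_{k,1}N_{k,m}\equiv N_{k,m+1}.$$
Let $w=\Phi_k^{-1}(e(\lambda^{-n}\tau))$, using the local inverse near $(0,e_2(0))$. For $0\le m\le n$, the points $L^mw$ are bounded, and the product of their coordinates is $O(\rho^n)$.

So the points $\Phi_kN_{k,m}L^mw$ form a pseudo-orbit of $f$ with errors $O(n^{M_k}\rho^{kn})$. For large $n$, it lies in a compact set independent of $k$. Let $M\geq1$ be a Lipschitz constant for $f$ near this set. For large $k$ we obtain
$$f^n(e(\lambda^{-n}\tau))=\Phi_kN_{k,n}L^nw+O(n^{M_k+1}M^n\rho^{kn}).$$
The main term is a holomorphic function of $\tau$ and of finitely many quantities $n^l\lambda^{-in}\mu^{jn}$ with $i+j\ge1$. Its series agrees with $\Phi_uN^n(u^{-1}e_1(u\tau),ve_2(u\tau))$ up to degree $k-2$. Let $k\to\infty$, and then put $n=0$ in the coefficients. ∎

Fix $c\in\mathcal H$. By the implicit function theorem, the curve of Lemma 4.1 crosses $W^s$ near $c$. Any holomorphic function of its jet at the crossing has an expansion, which is computed by formal substitution.

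If $e$ is the unstable curve at $a$, the pseudo-orbit in the proof shows that this crossing is $a*_nc$. In the chart $\Phi_u$, the formal curve is then $y=vA(ux)$, with $d\tau=\omega(a)^{-1}e^{\alpha(ux)}dx$. It meets $x=C(y)$ at $(X/u,Y)$, where
$$X=uC(Y)=u\zeta(c)+O(uv),\qquad Y=vA(X)=v\eta(a)+O(uv).$$
Here and below, $A,\alpha$ belong to $a$, and $C,\gamma$ belong to $c$.

Put $J=1-uvA'(X)C'(Y)$. Taking the determinant of the two tangent vectors gives $\omega(a*_nc)\approx\omega(a)\omega(c)e^{-\alpha(X)-\gamma(Y)}J$. Therefore
$$\ell_n(a,c):=\log\frac{\omega(a)\omega(c)}{\omega(a*_nc)}\approx\alpha(u\zeta(c))+\gamma(v\eta(a))+O(uv), \tag{4.1}$$
where we take the branch tending to $0$, and $O(uv)$ denotes a multiple of $uv$. Also
$$\eta(a*_nc)\approx\eta(c)+\omega(c)^{-1}\int_0^Ye^{\gamma(y)}dy. \tag{4.2}$$
Finally, there is a series $k_c(y)$, depending only on $c$, such that
$$\alpha_1(a*_nc)\approx k_c(Y)+\frac{e^{\gamma}}{\omega(c)}\left(\frac{u\alpha'+2uv\gamma'A'}{J}+\frac{u^2vC'A''+u^2v^2C''A'^2}{J^2}\right). \tag{4.3}$$
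In (4.3), $A,\alpha$ and their derivatives are evaluated at $X$, and $C,\gamma$ and their derivatives at $Y$.

To verify (4.3), put $\xi=x-C(y)$. The first component of $\Phi_s^{-1}\Phi_u$ at $c$ has the form $\xi E(y)+\frac12\xi^2E_2(y)+O(\xi^3)$, and preservation of area gives $E=\omega(c)e^{-\gamma}$. Restrict this component to a curve $y=\hat A(x)$ with $dt$ proportional to $e^{\hat\alpha}dx$, obtaining a function $F(x)$. At $\xi=0$, with $J=1-\hat A'C'$,
$$F'=JE,\qquad F''=-(C'\hat A''+C''\hat A'^2+2J\gamma'\hat A')E+J^2E_2 .$$
The invariant $\alpha_1$ of this curve is $(\hat\alpha'F'-F'')/F'^2$. This gives (4.3), with $k_c=-E_2/E^2$.

We put $\kappa(c)=k_c'(0)$.

## 5. Three non-degeneracy results

**Proposition 5.1.** *The function $A_1$ on $\mathcal H$ satisfies no nontrivial polynomial equation whose coefficients are entire functions of $\eta$. The same holds for $C_1$ and $\zeta$.*

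*Proof.* Take such an equation of minimal degree in $A_1$. Its degree is positive, and its derivative with respect to $A_1$ is nonzero at some $c\in\mathcal H$. The implicit function theorem gives a holomorphic line field along $W^s$ near $c$ which is tangent to $W^u$ at $a*_nc$, for every $a$ and all large $n$.

Let $e(y)=\sum e_jy^j$ be its slope in the chart $\Phi_u$. Then $uvA'(X)=e(Y)$ for all $a$. Comparing the terms of largest size, we find that either $A_1\equiv0$, or $A_1\equiv e_j\eta^j$ for some $j$. So there is a holomorphic line field along all of $W^s$, transverse to $W^s$ and tangent to $W^u$ on $\mathcal H$.

To match the notation of §3, replace $f$ by $f^{-1}$. We now have a line field $\mathcal E$ along $W^u$, transverse to $W^u$ and tangent to $W^s$ on $\mathcal H$. It is invariant, by the identity principle.

Choose linear coordinates $(z_1,z_2)$ whose axes are the unstable and stable eigenspaces at $p$. Let $\varphi_u$ and $\varphi_s$ be the slopes $dz_1/dz_2$ of $\mathcal E$ and of $TW^s$. We check the hypotheses of Theorem 3.1.

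Condition (a) is clear. The field $\mathcal E$ is spanned by an entire vector field $Z$ with $\det(\psi_u',Z)=1$. It satisfies $\mu Z(\lambda\zeta)=Df_{\psi_u(\zeta)}Z(\zeta)$. Iterating this equation, and the one for $\psi_s'$, gives (b).

For (c), use the coordinates of §3. On a horizontal graph $H\subset W^u$, the field $\mathcal E$ is spanned by $\partial_y+w_H(x)(\partial_x+H'\partial_y)$, with $w_H$ holomorphic. Invariance gives a disk $\mathbb D'\Subset\mathbb D$ and a constant $M$ with
$$\|w_{SH}\|_{\mathbb D}\le M(1+\|w_H\|_{\mathbb D'})\qquad(S=\Gamma,S_0,S_1).$$
At the points $H\cap V_j$, $1\le j\le k$, the field is tangent to $V_j$, so $|w_H|\le1$. These points lie in $|x|\le\frac12$, and are separated by a constant depending only on $k$. Subtract the Lagrange interpolation polynomial and divide by the Blaschke product with these zeros. This gives
$$\|w_H\|_{\mathbb D'}\le M_k+\theta^k\|w_H\|_{\mathbb D},$$
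with $\theta<1$ independent of $k$. For a fixed large $k$, we get $\|w_{SH}\|_{\mathbb D}\le\frac12\|w_H\|_{\mathbb D}+\text{const}$.

Starting from the axis, we conclude that $w_H$ is uniformly bounded on all $H_i^\varepsilon$, $i\in\mathbb N$. So $\varphi_u$ is bounded on $H_i^\varepsilon\cap B_r$ when $r$ and $\varepsilon$ are small. The bound for $\varphi_s$ is clear, and (c) follows.

Theorem 3.1 extends $\mathcal E$ to an algebraic germ of line field at $p$. This germ is invariant, since it is invariant on infinitely many horizontal graphs accumulating on the axis. By Lemma 3.2, $f$ preserves a rational line field. This contradicts (F2). ∎

**Proposition 5.2.** *On $\mathcal H$, the function $\alpha_1$ is not a polynomial in $\eta$, and $\gamma_1$ is not a polynomial in $\zeta$.*

*Proof.* Suppose that $\alpha_1\in\mathbb C[\eta]$. We construct an invariant affine connection and derive a contradiction from it.

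**Step 1: a formal connection.** By (4.2), the right side of (4.3) equals a series in $Y$ depending only on $c$. Put $\beta_1=\alpha'$ and $\beta_2=A''-\alpha'A'$. Multiplying by $\omega(c)e^{-\gamma}J^2$, we obtain, for all $a,c$,
$$u\beta_1(X)+u^2vC'(Y)\beta_2(X)=\sum_{l=0}^2\big(uvA'(X)\big)^l\,r_l(Y). \tag{5.1}$$
The series $\beta_i$ depend only on $a$, and the series $r_l$ only on $c$.

Assign to their Taylor coefficients $\beta_{1,k}$, $\beta_{2,k}$, $r_{l,j}$ the sizes of $u^{k+1}$, $u^{k+2}v$, $u^lv^{l+j}$ respectively. Suppose that all coefficients of size greater than $s$ vanish identically on $\mathcal H$. The part of (5.1) of size $s$ is then
$$\beta_{1,k}(a)\,\zeta(c)^k+\beta_{2,k'}(a)\,\zeta(c)^{k'}C_1(c)=\sum_l\eta(a)^{j_l}A_1(a)^l\,r_{l,j_l}(c). \tag{5.2}$$
The indices are determined by $s$, and a term is omitted if no index has that size.

By Proposition 5.1, $\zeta^k$ and $\zeta^{k'}C_1$ are linearly independent. So $\beta_{1,k}$ and $\beta_{2,k'}$ are linear combinations, with constant coefficients, of the functions $\eta^{j_l}A_1^l$.

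Since $X=uC(Y)$ and $Y=vA(X)$, and the sizes agree, each of the following operations preserves (5.1):

* subtract $x^kA^{j_l}A'^l$ from $\beta_1$, and $C^ky^{j_l}$ from $r_l$;
* subtract $x^{k'}A^{j_l}A'^l$ from $\beta_2$, and $C'C^{k'}y^{j_l}$ from $r_l$.

They do not affect coefficients of size greater than $s$. Suitable multiples of them make the left side of (5.2) vanish. The $r_{l,j_l}$ then vanish too, because the functions $\eta^{j_l}A_1^l$ are linearly independent by Proposition 5.1.

The sizes form a sequence decreasing to $0$. By induction, the original series satisfy
$$\beta_i(x)=Q_i(x,A(x),A'(x))\qquad(i=1,2),$$
where the $Q_i(x,y,m)$ are independent of $a$, have degree at most $2$ in $m$, and obey
$$uQ_1(ux,y,m)=Q_1(x,vy,uvm),\qquad u^2vQ_2(ux,y,m)=Q_2(x,vy,uvm). \tag{5.3}$$
In particular, $Q_i\in\mathbb C[y,m][[x]]\cap\mathbb C[x,m][[y]]$.

An unstable curve has $(x_{tt},y_{tt})=(-\beta_1,\beta_2)x_t^2$. So it solves
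$$x_{tt}=-x_t^2\,Q_1(x,y,y_t/x_t),\qquad y_{tt}=x_t^2\,Q_2(x,y,y_t/x_t).$$
These are the geodesic equations of a formal torsion-free connection $\nabla$.

**Step 2: algebraization.** Transport $\nabla$ by $\Phi_s$ and restrict its Christoffel symbols to $W^s$. This gives a connection $\nabla^s$ along $W^s$, whose symbols in the linear coordinates of $\mathbb C^2$ are entire in $\eta$. Define $\nabla^u$ along $W^u$ in the same way, using $\Phi_u$.

The curve $\psi_u$ has zero $\nabla^s$-acceleration at every point of $\mathcal H$. By Proposition 5.1, this property characterizes $\nabla^s$. Hence $\nabla^s$ is $f$-invariant.

Fix $c\in\mathcal H$ and work in the chart $\Phi_u$. Along $x=C(y)$, the difference $\nabla^s-\nabla$ is a vector-valued quadratic form. Write its value on $(1,m)$ as $\sum_{l\le2}\Delta_l(y)m^l$. By (5.3), the formal parametrized curves $y=vA(ux)$ are geodesics of $\nabla$. So the vanishing of the $\nabla^s$-acceleration at $a*_nc$ gives
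$$\sum_l\Delta_l(Y)(uvA'(X))^l=0\quad\text{for all }a .$$
If some $\Delta_l$ were nonzero, the terms of largest size would contradict Proposition 5.1. Thus $\nabla^u=\nabla^s$ on $\mathcal H$, and consequently $\nabla^u$ is invariant too.

The map $f$ acts on Christoffel symbols by affine maps whose coefficients are polynomial on $\mathbb C^2$. Iterating this action gives condition (b) of Theorem 3.1. It also gives (c), since $H_i^\varepsilon$ and $V_i^\varepsilon$ are reached from the axes in $O(1+\log i)$ iterations inside a fixed compact set.

By Theorem 3.1 and Lemma 3.2, $\nabla^u$ and $\nabla^s$ extend to an invariant polynomial connection on $\mathbb C^2$. The curve $\psi_u$ is a geodesic for it, since its acceleration vanishes on $\mathcal H$.

**Step 3: contradiction.** Write the curvature as $\mathsf R\,dz_1\wedge dz_2$, with $\mathsf R$ a field of endomorphisms. The quadratic form $w\mapsto\det(w,\mathsf Rw)$ is $f$-invariant, because the Jacobian factors cancel. So it vanishes on vectors tangent to $W^u$, which are contracted by $f^{-1}$. By Proposition 5.1, it vanishes identically along $W^s$. It then vanishes everywhere, by Zariski density.

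Thus $\mathsf R$ is scalar, and the induced connection on $\mathbb P(T\mathbb C^2)$ is flat. The line $T_pW^u$ extends to a parallel holomorphic line field on $\mathbb C^2$, which is tangent to the geodesic $W^u$. Its restriction to $W^s$ gives a linear equation for $A_1$ with entire coefficients. This contradicts Proposition 5.1. ∎

**Proposition 5.3.** *If $|\lambda\mu|=1$, then $\kappa$ is not identically zero on $\mathcal H$.*

*Proof.* Put $Z(\zeta)=\partial_y\Phi_u(\zeta,0)$, and deform $\psi_u$ to $\psi_u+\varepsilon Z$. A dot denotes the derivative at $\varepsilon=0$ of the invariants of this curve at its crossing with $W^s$ near $a$.

To first order in $\varepsilon$, the deformed curve is the line $y=\varepsilon$ in the chart $\Phi_u$, parametrized by $x$. So the computation after (4.3) gives $\dot\alpha_1=\kappa$. In the chart $\Phi_s$, the relation $\det(\psi_u',Z)=1$ gives $\dot A=dt/dx=\omega^{-1}e^\alpha$. Hence
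$$\dot\alpha_1=\kappa,\qquad\dot\eta=1/\omega,\qquad\dot A_1=\alpha_1/\omega .$$

Since $|\lambda\mu|=1$, we have $N(x,y)\equiv(x+\beta x^2y,\,y)$ modulo $y^2$, for some constant $\beta$. Differentiating $f^n\Phi=\Phi L^nN^n$ gives
$$\mu^nZ(\lambda^n\zeta)=Df^n\big(Z(\zeta)-n\beta\zeta^2\psi_u'(\zeta)\big).$$
First variations are linear in the deforming vector field. The second term therefore contributes $n$ times a sequence with an expansion, and disappears under $\approx$. So the series for $\mu^n\kappa(a*_nc)$ is obtained by applying the dot to the data of $a$ in (4.3).

Suppose that $\kappa\equiv0$. The monomials of size $\rho^2$ are $u^2,uv,v^2$. Their coefficients in (4.3) add up to
$$\tfrac12k_c''(0)\,\eta^2+\omega(c)^{-1}\big(2\alpha_2\,\zeta(c)+(\alpha_1\eta+2A_1)\,\gamma_1(c)\big).$$
The dot of this expression must vanish. After multiplication by $\omega(a)\omega(c)$, this says
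$$3\alpha_1(a)\gamma_1(c)+\eta(a)\cdot\omega(c)k_c''(0)+2\omega(a)\dot\alpha_2(a)\cdot\zeta(c)=0 .$$
Work modulo $\mathbb C\eta$ in the variable $a$, and modulo $\mathbb C\zeta$ in the variable $c$. We find that $\alpha_1\in\mathbb C\eta$ or $\gamma_1\in\mathbb C\zeta$, contrary to Proposition 5.2. ∎

## 6. Proof of Theorem 2.2

Identify $\tilde{\mathcal H}$ with $\mathcal H$ by $h$. By (2.1), $\operatorname{Re}\ell_n=\operatorname{Re}\tilde\ell_n$ for large $n$.

**Step 1: the modulus of $\omega$ determines $\omega$ up to conjugation.** Put $\Theta(a,c)=[\ell_n(a,c)]_\rho$. Let $\mathcal V$ be the span of the functions $\Theta(\cdot,c)$ on $\mathcal H$. Formula (4.1) and Proposition 5.2 give three cases.

* If $|\lambda\mu|<1$, then $\Theta=\alpha_1\otimes\zeta$, and $\mathcal V$ has basis $\alpha_1$.
* If $|\lambda\mu|>1$, then $\Theta=\eta\otimes\gamma_1$, and $\mathcal V$ has basis $\eta$.
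* If $|\lambda\mu|=1$, then $\Theta=\alpha_1\otimes\zeta+\eta\otimes\gamma_1$, and $\mathcal V$ has basis $\eta,\alpha_1$.

For $c\in\mathcal H$ and a function $e$ on $\mathcal H$, put $(D_ce)(a)=[e(a*_nc)]_\rho$ whenever this is defined. By (4.2) and (4.3), in the first two cases $D_c$ acts on $\mathcal V$ as multiplication by $\omega(c)^{-1}$. In the third case,
$$D_c\eta=\omega(c)^{-1}\eta,\qquad D_c\alpha_1=\omega(c)^{-1}\alpha_1+\kappa(c)\eta. \tag{6.1}$$
In all cases the $D_c$ commute on $\mathcal V$, with the single joint eigenvalue $c\mapsto\omega(c)^{-1}$. On $\overline{\mathcal V}$ the joint eigenvalue is $\bar\omega^{-1}$. Recall that generalized eigenspaces for distinct joint eigenvalues are linearly independent.

We claim that
$$\operatorname{Re}\Theta\not\equiv0. \tag{6.2}$$
Otherwise $\mathcal V=\overline{\mathcal V}$, so $\omega$ is real. Then $\ell_n$ and $\Theta$ are real, so $\Theta=0$. This is impossible.

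Thus $\rho$ is the largest $s$ with $[\operatorname{Re}\ell_n]_s\not\equiv0$. Consequently $\tilde\rho=\rho$ and $\operatorname{Re}\tilde\Theta=\operatorname{Re}\Theta$, and $f$ and $g$ define the same operators $D_c$. By (6.2), the spaces $\mathcal V+\overline{\mathcal V}$ and $\tilde{\mathcal V}+\overline{\tilde{\mathcal V}}$ have nonzero intersection. Comparing joint eigenvalues gives $\tilde\omega\equiv\omega$ or $\tilde\omega\equiv\bar\omega$.

In the second case, replace $(g,h)$ by $(\bar g,\sigma h)$. From now on $\tilde\omega=\omega$. Hence $\tilde\ell_n=\ell_n$, $\tilde\Theta=\Theta$ and $\tilde{\mathcal V}=\mathcal V$.

**Step 2: $\omega$ determines $\zeta$ and $\eta$ up to scalars.** Since $|\tilde\lambda|=|\lambda|$, $\tilde\rho=\rho$ and $\dim\tilde{\mathcal V}=\dim\mathcal V$, both maps fall into the same case.

In the first case, $\tilde\zeta$ is proportional to $\zeta$. In the second, $\tilde\eta$ is proportional to $\eta$. In the third, (6.1) and Proposition 5.3 show that $\mathbb C\eta$ is the only common eigenline of the $D_c$ in $\mathcal V$. So again $\tilde\eta$ is proportional to $\eta$.

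Either proportionality implies the other. We prove this without using $|\tilde\lambda|=|\lambda|$, so that the mirror argument also applies. Suppose that $\tilde\eta\in\mathbb C\eta$. Exchanging $f$ and $g$ if necessary, assume that $s:=|\lambda|^{-1}\ge|\tilde\lambda|^{-1}$. Work modulo polynomials in $\eta$ in the variable $a$. By (4.1),
$$[\ell_n]_s\equiv\alpha_1\otimes\zeta,$$
while $[\tilde\ell_n]_s$ is congruent to $\tilde\alpha_1\otimes\tilde\zeta$ or to $0$. By Proposition 5.2, $\tilde\zeta$ is proportional to $\zeta$.

**Step 3: the polynomial map.** Rescale $\tilde\psi_u,\tilde\psi_s$ so that $\tilde\zeta=\zeta$ and $\tilde\eta=\eta$. This multiplies $\tilde\omega$ by a constant. Since $hf=gh$, we have $\tilde\lambda=\lambda$ and $\tilde\mu=\mu$. By symmetry, we may assume $\deg g\le\deg f$.

Regard $\tilde\psi_u$ and $\tilde\psi_s$ as $\mathbb C^2$-valued functions along $W^u$ and $W^s$. Their coordinates satisfy (a) and (b) of Theorem 3.1. It remains to check (c).

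Choose the Cantor families so that the points $h(z_i)$ lie in a compact hyperbolic set for $g$. This is possible by the third property of the graphs $H_i$ and the uniform continuity of $h$.

On $H_i$, the parameter $\zeta$ is a univalent function of $x\in\mathbb D$. Its derivative at $0$ is comparable in modulus to $|\omega(z_i)|^{-1}$. By Koebe's distortion theorem, for $r\le\frac12$,
$$|\zeta-\zeta(z_i)|\le Mr/|\omega(z_i)|\quad\text{on }H_i\cap B_r .$$

At the points $h(z_i)$, the parameter $\tilde\eta$ is bounded, and the angle between the stable and unstable directions is bounded below. So $\|\tilde\psi_u'(\zeta(z_i))\|$ is comparable to $|\omega(z_i)|$. The local unstable manifolds at these points are graphs of uniform size. By Koebe's one-quarter theorem, their parameter domains contain the disks
$$|\zeta-\zeta(z_i)|\le M^{-1}/|\omega(z_i)|,$$
with $M$ independent of $i$.

For small $r$, the map $\tilde\psi_u$ is therefore bounded on $H_i\cap B_r$, uniformly in $i$. Now $H_i^\varepsilon\cap B_r\subset f^n(H_i\cap B_r)$, with $n$ depending only on $\varepsilon$. Applying $g^n$ gives (c) for $\tilde\psi_u$. The stable side is symmetric.

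Theorem 3.1 gives an algebraic germ $U$ with $U\psi_u=\tilde\psi_u$ and $U\psi_s=\tilde\psi_s$ on all sheets near $p$. Hence $Uf=gU$ near $p$, and $DU_p$ is invertible. Apply Lemma 3.2 to $U$ and to its local inverse. Both are polynomial, so $U$ is a polynomial automorphism. By analytic continuation $U\psi_u=\tilde\psi_u$ on $\mathbb C$, so $U=h$ on $\mathcal H$. ∎

## 7. Proofs of the main results

**Proof of Theorem A.** For every $n$, the map $h$ injects the saddles fixed by $f^n$ into the fixed points of $g^n$, and similarly for $h^{-1}$. By the counts in (F1) and (F3), the degrees are equal, and there is a saddle $p$ such that $\tilde p=h(p)$ is a saddle. Pass to iterates fixing these points. Then $|\tilde\lambda|=|\lambda|$.

Let $a\in\mathcal H$, and let $q_n$ be the saddles shadowing it. Then $h(a)$ is homoclinic to $\tilde p$, and the points $h(q_n)$ shadow it. Lemma 2.1 gives $|\tilde\omega(h(a))|=|\omega(a)|\neq0$. The same argument applies to $h^{-1}$. So $h$ restricts to a marking satisfying the hypotheses of Theorem 2.2. If unstable multipliers are preserved, Lemma 2.1 gives $\tilde\omega\circ h=\omega$.

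Since $\mathcal H$ is dense in $J^*_f$, we get $h=U$ or $h=\sigma U$ on $J_f^*$. Since $J^*_f$ is Zariski dense, $U$ conjugates the original map $f$ to $g$ or $\bar g$. ∎

**Proof of Corollary B.** A $C^1$ conjugacy preserves the moduli of the eigenvalues at periodic points. In particular, a global one maps saddles onto saddles, hence $J^*_f$ onto $J^*_g$. Apply Theorem A. ∎

**Proof of Theorem C.** (1) It suffices to treat a family $(f_t)$ over a small disk $\Delta$. The sets $K_t$ are then uniformly bounded. Replace the family by its $k$-th iterate and shrink $\Delta$, so that there is a holomorphically moving saddle fixed point $p(t)$ with
$$\inf_\Delta|\lambda(t)|>\max\big(1,\sup_\Delta|\operatorname{Jac}f_t|\big).$$

Fix $t_0\in\Delta$ and $a\in\mathcal H_{t_0}$, with shadowing saddles $q_n$. Consider the irreducible component through $(t_0,q_n)$ of the curve $\{(t,z):f^n_t(z)=z\}$. It is proper over $\Delta$, and the trace of $Df^n_t$ is constant on it. By Lemma 2.1, for large $n$ this trace differs from $1+(\operatorname{Jac}f_t)^n$ for all $t$. So $1$ is never an eigenvalue, and the component is a graph $q_n(t)$ over $\Delta$.

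For $t$ near $t_0$, structural stability shows that the points $q_n(t)$ shadow the continuation $a(t)$ of $a$. Their traces are $\lambda(t)^n(\omega(a(t))+o(1))$, and do not depend on $t$. Hence $\lambda(t)$ and $\omega(a(t))$ are constant near $t_0$.

By Vitali's theorem, $q_n(t)$ converges on all of $\Delta$ to a holomorphic extension of $a(t)$. By the same theorem, $f_t^{\pm n}(a(t))\to p(t)$ locally uniformly on $\Delta$. Thus $a(t)$ lies on the stable and unstable manifolds of $p(t)$, with holomorphic parameters. The function $\omega(a(t))$ is then holomorphic, hence a nonzero constant. So the intersection remains transverse throughout $\Delta$.

Transverse intersections have unique continuations, so they collide neither with each other nor with $p(t)$. Since $t_0$ was arbitrary, $a\mapsto a(t)$ is an equivariant bijection $\mathcal H_{t_0}\to\mathcal H_t$ preserving $\omega$.

This bijection is a marking. Indeed, suppose that $a_j,c_j$ lie in a compact hyperbolic set and $a_j-c_j\to0$. Then $a_j(t)-c_j(t)\to0$ near $t_0$ by structural stability, and on $\Delta$ by Vitali's theorem. The same holds for the inverse.

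By Theorem 2.2, the $k$-th iterates of the original maps are all conjugate. Repeating the normal form of a map $k$ times gives a normal form of its $k$-th iterate. By (F1), the family takes finitely many values, so it is constant.

In an irreducible algebraic family where saddles persist, the stable multiplier of a saddle and the inverse of its unstable multiplier are bounded algebraic functions. They are therefore constant, and the above applies.

(2) The spectrum determines the degree. Normal forms of a given degree form finitely many affine varieties. On each of them, the symmetric functions of the traces at the $d^n$ fixed points of $f^n$ are regular functions. So the set of normal forms with a given spectrum is algebraic. Along any holomorphic disk in this set, the trace of a saddle takes finitely many values, hence is locally constant. By (1), the set has dimension zero, so it is finite. ∎

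**Proof of Corollary D.** (1) If $\chi_f$ were constant on saddles, Lemma 2.1, applied to an iterate, would give $|\omega|\equiv1$. Then $\operatorname{Re}\ell_n\equiv0$, contrary to (6.2).

(2) The map $\sigma:J^*_f\to J^*_{\bar f}$ preserves unstable multipliers. By Theorem A, it is the restriction of a polynomial automorphism $U$. The map $\iota=U^{-1}\sigma$ fixes $J^*_f$ pointwise. By Zariski density, $\iota^2=\mathrm{id}$ and $\iota f=f\iota$. So $\iota$ is an algebraic real structure on the affine plane. Every such structure is polynomially conjugate to $\sigma$ [Ka]. ∎
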